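\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[utf8]{inputenc}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ew}{e^{\nu\cdot x}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

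\title[An explicit inverse]{An explicit inverse of the initial-to-final-state map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Data-driven prediction in quantum mechanics asks us to compute the evolution generated by $-\Delta+V(t,x)$ on $[0,T]$ from the map that sends initial states to final states, without knowing $V$. Caro and Ruiz proved that this map determines potentials with super-exponential decay. We give a closed formula for the evolution. The position operator at an intermediate time is the limit, in operator norm, of rescaled logarithms of geometric means of the exponentials of the initial and final position operators. The wave functions and the potential follow from further explicit formulas.

The result holds in every dimension $n\geq1$ and needs neither smallness nor decay. It allows scaling-critical singularities, many-body Coulomb interactions and sublinear growth, and it fails for linear growth. The phases of the final states are not used. The same argument inverts the non-abelian X-ray transform in the plane for fields of arbitrary size.
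\end{abstract}

\maketitle

\section{Introduction}

The wave function of a quantum system with configuration space $\R^n$, subject to an electric potential $V=V(t,x)$, solves
\begin{equation}\label{pb:IVP}
\left\{\begin{aligned}
&i\partial_t u=-\Delta u+Vu&&\text{in }\Sigma=(0,T)\times\R^n,\\
&u(0,\cdot)=f&&\text{in }\R^n.
\end{aligned}\right.
\end{equation}
For the potentials considered below, each $f\in L^2(\R^n)$ gives rise to one \emph{physical solution} $u=\U f\in C([0,T];L^2(\R^n))$. The operators $\U_tf=u(t,\cdot)$ are bounded and invertible, and $\U_T$ is called the \emph{initial-to-final-state map}.

Caro and Ruiz introduced this map in \cite{CR1} as a model for data-driven prediction. The goal, as described in \cite{CR2}, is to invert
\[\U\longmapsto\U_T\]
by a computation in which $V$ does not appear. They showed that an inverse exists if $n\geq2$ and $V$ decays super-exponentially, first for bounded potentials \cite{CR1} and then for scaling-critical ones \cite{CR2}. Their argument compares two potentials and does not produce the inverse. In this paper we write the inverse down, for a class of potentials that need not decay.

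\begin{definition}\label{def:adm}
A measurable potential is \emph{admissible} if $V=V^\sharp+V^\flat$, where:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $V^\sharp$ is real, $V^\sharp(\cdot,0)$ is bounded, and $|V^\sharp(t,x)-V^\sharp(t,y)|\leq\mathsf m(|x-y|)$ for a non-decreasing function $\mathsf m$ with $\mathsf m(0^+)=0$ and $\mathsf m(r)=o(r)$ as $r\to\infty$.
\item $V^\flat$ is a finite sum $\sum_jV_j(t,\pi_jx)$. Here $\pi_j$ is the orthogonal projection onto a subspace $E_j$ of dimension $d_j\geq1$, and $V_j\in L^{a_j}((0,T);L^{b_j}(E_j))$ is complex valued, with
\[2-\frac2{a_j}=\frac{d_j}{b_j},\qquad1\leq a_j<\infty,\quad1\leq b_j\leq\infty.\]
If $b_j=\infty$, then $V_j(t,\cdot)$ is uniformly continuous for almost every $t$.
\end{enumerate}
For an interval $J$ we put $\|V^\flat\|_J=\sum_j\|V_j\|_{L^{a_j}(J\cap(0,T);L^{b_j})}$. A time $t\in(0,T)$ is \emph{regular} if $\int_0^1\|V^\flat\|_{(t-s,t+s)}\,\dd s/s<\infty$.
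\end{definition}

Almost every time is regular, by Lebesgue's differentiation theorem. Every time is regular if the $V_j$ are subcritical, that is, integrable in $t$ to a power larger than $a_j$. The class contains bounded uniformly continuous potentials, and many-body Coulomb potentials with arbitrarily moving nuclei. It also contains the potentials of \cite{CR2}, apart from the endpoint $(a,b)=(\infty,n/2)$.\footnote{When $(a,b)=(1,\infty)$, the decay assumed there gives $V(t,\cdot)\in L^n$. Mollifying at a small scale depending on $t$ leaves a remainder in $L^\infty((0,T);L^n)$.}

We want to compute the position operator in the Heisenberg picture,
\[\x(t)=\U_t^{-1}\,x\,\U_t,\qquad e^{ik\cdot\x(t)}=\U_t^{-1}e^{ik\cdot x}\,\U_t\quad(k\in\R^n).\]
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and the inner product of $L^2=L^2(\R^n)$. For $\nu\in\R^n\setminus\{0\}$, set
\[\D_\nu=\{f\in L^2:\ \ew f\in L^2,\ \ew\,\U_Tf\in L^2\}.\]
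Let $\A_\nu$ be the closure of the operator $\ew f\mapsto\ew\,\U_Tf$, $f\in\D_\nu$, and let $|\A_\nu|=(\A_\nu^*\A_\nu)^{1/2}$. Finally, let $\G_\nu(t)$ be the self-adjoint operator associated with the closure of the quadratic form
\[f\in\D_\nu\longmapsto\big\||\A_\nu|^{t/T}\ew f\big\|^2.\]
These objects are built from $\U_T$ alone. Formally,
\[\G_\nu(t)=P^{1/2}\big(P^{-1/2}QP^{-1/2}\big)^{t/T}P^{1/2},\qquad P=e^{2\nu\cdot x},\quad Q=\U_T^*e^{2\nu\cdot x}\,\U_T,\]
which is the weighted geometric mean of $P$ and $Q$ in the sense of \cite{PW,KA}.

\begin{main-theorem}\label{th:1}\sl
Consider $n\geq1$, an admissible potential $V$ and a regular time $t$. Then $\A_\nu$ and $\G_\nu(t)$ are well defined for all $\nu\neq0$. There is a function $\kappa(\lambda)=o(\lambda)$ as $\lambda\to\infty$, which is constant if $V^\sharp=0$, such that
\begin{equation}\label{in:main}
e^{-\kappa(|\nu|)}\|\ew\,\U_tf\|\leq\big\||\A_\nu|^{t/T}\ew f\big\|\leq e^{\kappa(|\nu|)}\|\ew\,\U_tf\|\qquad\forall f\in\D_\nu.
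\end{equation}
If $V$ is real, then for all $\omega\in\Sph^{n-1}$ and $\lambda>0$ the operators $\log\G_{\lambda\omega}(t)$ and $\omega\cdot\x(t)$ have the same domain, and
\begin{equation}\label{in:formula}
\Big\|\,\omega\cdot\x(t)-\frac1{2\lambda}\log\G_{\lambda\omega}(t)\Big\|_{\mathcal L(L^2)}\leq\frac{\kappa(\lambda)}\lambda.
\end{equation}
\end{main-theorem}

For complex $V$, the operator $\omega\cdot\x(t)$ is computed from the two families $\G_{\pm\lambda\omega}(t)$; see Remark \ref{rem:complex}. In both cases $e^{ik\cdot\x(t)}$ is strongly continuous in $t$, so it becomes known at all times. Our second theorem completes the inversion.

\begin{main-theorem}\label{th:2}\sl
Let $V$ be admissible.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Assume that $V^\sharp=0$, and that $V_j(t,\cdot)$ tends to zero at infinity whenever $b_j=\infty$. Let $\omega\in\Sph^{n-1}$ satisfy $\pi_j\omega\neq0$ for all $j$. Then, for all $t\in[0,T]$ and $f\in L^2$,
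\begin{equation}\label{id:wave}
\U_t^{-1}f=\lim_{k\to\infty}e^{ik\omega\cdot\x(t)}\,e^{-it\Delta}\,e^{-ik\omega\cdot x}f.
\end{equation}
\item In general, given $f,g\in L^2$, put $\varrho(t,x,y)=\U_tf(x)\,\overline{(\U_t^{-1})^*g(y)}$. Then, for $t\in[0,T)$ and $k,z\in\R^n$,
\begin{equation}\label{id:rho}
\int_{\R^n}e^{ik\cdot x}\varrho(t,x+z,x)\,\dd x=\lim_{s\downarrow0}e^{i\frac{|z|^2}{4s}}\big\langle e^{ik\cdot\x(t)}e^{i\frac z{2s}\cdot\x(t+s)}e^{-i\frac z{2s}\cdot\x(t)}f,g\big\rangle.
\end{equation}
This gives $\U_t$ up to a scalar factor. The identity
\begin{equation}\label{id:V}
\big(V(t,x)-V(t,y)\big)\varrho=(i\partial_t+\Delta_x-\Delta_y)\varrho
\end{equation}
then gives $V$ up to a function of time.
\end{enumerate}
\end{main-theorem}

The operator $|\A_\nu|$ depends only on the moments $\int e^{2\nu\cdot x}|\U_Tf|^2$, so the phases of the final states are never used. In particular, two admissible potentials with $|\U_T^1f|=|\U_T^2f|$ for all $f$ differ by a function of time. For real $V$, the moments with $\nu=\lambda\omega$ equal $\|e^{\lambda\omega\cdot\x(T)}f\|^2$, and $\omega\cdot\x(T)$ is determined by its quadratic form. Hence, for real potentials as in (a), the whole evolution is computed from one scalar observable: the mean final value $\int\omega\cdot x\,|\U_Tf|^2$ of a single coordinate, as a function of $f$. The formula also tolerates detector errors; see Remark \ref{rem:noise}.

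The growth condition is sharp, since no prediction is possible for potentials that grow linearly (Section \ref{sec:limits}). Two cases are not covered here: the endpoint $a_j=\infty$, and bounded potentials that neither decay nor are uniformly continuous.

Besides \cite{CR1,CR2}, the literature on this problem contains uniqueness theorems for time-independent potentials with polynomial or $L^1$ decay \cite{CCPZ1,CCPZ2}. Cañizares and Zacharopoulos \cite{CZ} proved stability estimates, which for time-dependent potentials are logarithmic and again assume super-exponential decay. Jia \cite{Jia} studied a related scattering problem for compactly supported perturbations. The closest reconstruction results known to us come from scattering theory. For $n\geq2$, the high-velocity method of Enss and Weder \cite{EW} recovers short-range potentials, including time-dependent ones \cite{We}. It uses that the problem linearizes at high velocity, which requires decay and yields only $\int V(t,x)\,\dd x$ when $n=1$. For $n=1$, small decaying potentials are recovered through the Riemann--Hilbert problem of the KP-I equation \cite{Zh}. Theorem \ref{th:1} involves no linearization and no smallness. Only the elementary last step \eqref{id:wave} is a high-velocity limit.

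\subsection{General scheme to prove Theorem \ref{th:1}}
Write $D=-i\nabla$. Conjugation by $\ew$ adds to the generator of the evolution the self-adjoint term
\[\Lambda=2\nu\cdot D.\]
If $V=0$, then $|\A_\nu|=e^{T\Lambda}$ and \eqref{in:main} holds with $\kappa=0$. In general we proceed in three steps.

First, $\|\ew u(t)\|$ is logarithmically convex up to a factor $e^{\kappa(|\nu|)}$. Inequalities of this kind are due to Kenig, Ponce and Vega \cite{KPV}, Ionescu and Kenig \cite{IK}, and Escauriaza, Kenig, Ponce and Vega \cite{EKPV}. We pass from short intervals to $[0,T]$ in the manner of Wolff's reiteration theorem \cite{Wo}. It follows that a solution starting in a narrow spectral band of $|\A_\nu|$ has a definite exponential rate on all of $[0,T]$.

Second, solutions with different rates are almost orthogonal at regular times. This upgrades logarithmic convexity to the first inequality in \eqref{in:main}.

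Third, the second inequality in \eqref{in:main} is dual to the first one for the adjoint equation. To use this we must show that $\A_\nu^*$, which is defined through physical solutions, is generated by adjoint solutions that may grow exponentially. This is the counterpart of the extension of the orthogonality relation in \cite{CR1,CR2} and of the Runge approximation in \cite{CZ}. We derive it from a right inverse of the Schr\"odinger operator that is bounded both with and without the weight. A growing solution is only ever paired with a decaying one, and for this reason $V$ need not decay.

\subsection{Contents}
Section \ref{sec:weights} studies weighted solutions on short intervals. The first two steps are carried out in Section \ref{sec:convex} and the third in Section \ref{sec:physical}. Theorems \ref{th:1} and \ref{th:2} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. Section \ref{sec:limits} contains the counterexample for linear growth and the application to the non-abelian X-ray transform. Standard facts on the direct problem are proved in Appendix \ref{app}.

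\section{Solutions with exponential weights}\label{sec:weights}

In this section we reduce the conjugated equation to an ordinary differential equation with generator $\Lambda$ and a small forcing term.

\subsection{Preliminary discussion}\label{sec:pre}
Let $\gamma_\rho(x)=(\pi\rho^2)^{-n/2}e^{-|x|^2/\rho^2}$. The function $V^\sharp-V^\sharp*\gamma_\rho$ is bounded and uniformly continuous in $x$. It can be moved into $V^\flat$ without changing the regular times. For $|\alpha|\geq1$,
\[\partial^\alpha(V^\sharp*\gamma_\rho)(t,x+iy)=\int_{\R^n}[V^\sharp(t,x-z)-V^\sharp(t,x)]\,\partial^\alpha\gamma_\rho(z+iy)\,\dd z.\]
We may therefore assume that $V^\sharp$ is entire in $x$, and that its derivatives of positive order are bounded on each set $(0,T)\times\{|\mathrm{Im}\,x|\leq R\}$. Since $\mathsf m(r)=o(r)$, the number
\[\ell=\sup_\Sigma|\nabla V^\sharp|\]
can be made as small as we wish by taking $\rho$ large.

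Define $q_j,r_j$ by $2/q_j=1+1/a_j$ and $2/r_j=1+1/b_j$, and put $q=\max_jq_j\in[1,2)$. The letter $C$ denotes constants that depend only on $q$. Consider the space of functions on $\Sigma$
\[X=L^1_tL^2_x+\sum_jL^{q_j}_tL^{r_j}_{E_j}L^2_{E_j^\perp}\]
and its dual
\[X^\star=L^\infty_tL^2_x\cap\bigcap_jL^{q_j'}_tL^{r_j'}_{E_j}L^2_{E_j^\perp}.\]
By H\"older's inequality,
\begin{equation}\label{in:holder}
\|\one_JV^\flat u\|_X\leq\|V^\flat\|_J\|\one_Ju\|_{X^\star}.
\end{equation}
If an interval $J$ is partitioned into intervals $J_i$, then
\begin{equation}\label{in:partition}
\sum_i\|\one_{J_i}F\|_X^q\leq\|\one_JF\|_X^q,\qquad\|\one_Ju\|_{X^\star}\leq\big\|\big(\|\one_{J_i}u\|_{X^\star}\big)_i\big\|_{\ell^{q'}}.
\end{equation}
Let $X_\nu=e^{-\nu\cdot x}X$ and $X_\nu^\star=e^{-\nu\cdot x}X^\star$, so that the dual of $X_\nu$ is $X^\star_{-\nu}$. Write
\[P_V=i\partial_t+\Delta-V.\]
If $u\in X^\star_\nu$ and $P_Vu\in X_\nu$ in the sense of distributions, then $\ew u$ has a weakly continuous representative $[0,T]\to L^2$, which we always use. We call $u$ a \emph{$\nu$-solution} if $u\in X^\star_\nu$ and $P_Vu=0$. The physical solutions are the $0$-solutions.

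\begin{proposition}\label{prop:direct}\sl
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Consider $\nu\in\R^n$, $u\in X^\star_\nu$ and $v\in X^\star_{-\nu}$ with $P_Vu\in X_\nu$ and $P_{\overline V}v\in X_{-\nu}$. Then, for $0\leq s_0\leq s_1\leq T$,
\begin{equation}\label{id:green}
\int_{s_0}^{s_1}\!\!\int_{\R^n}\big[P_Vu\,\overline v-u\,\overline{P_{\overline V}v}\,\big]=i\langle u(s_1),v(s_1)\rangle-i\langle u(s_0),v(s_0)\rangle.
\end{equation}
\item For $f\in L^2$, $F\in X$ and $s\in[0,T]$, there is a unique $u\in X^\star$ with $P_Vu=F$ and $u(s)=f$. It is continuous in $L^2$, and $\|u\|_{X^\star}\lesssim\|f\|+\|F\|_X$. The constant is uniform in $s$, and remains uniform in $\rho$ if $V^\flat$ is replaced by $V^\flat*\gamma_\rho$.
\end{enumerate}
\end{proposition}

Let $U_V(t,s)$ denote the propagator. By \eqref{id:green}, $U_V(s,t)^*=U_{\overline V}(t,s)$. We write $U^\sharp=U_{V^\sharp}$, which is unitary, and fix $M$ with $\|U^\sharp(\cdot,s)f\|_{X^\star}\leq M\|f\|$ for all $s$.

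\subsection{Functions of bounded $p$-variation}
For $w:J\to L^2$, let
\[[w]_{p,J}=\sup_{t_0<\dots<t_m}\Big(\sum_i\|w(t_{i+1})-w(t_i)\|^p\Big)^{1/p},\qquad\|w\|_{p,J}=\sup_J\|w\|+[w]_{p,J}.\]
We use a decomposition from Koch and Tataru \cite{KT}. If $p\in[1,2]$, $w$ is right-continuous and $\|w\|_{p,J}\leq1$, then
\begin{equation}\label{id:steps}
w=\sum_{k\geq0}w_k\ \text{ uniformly},\qquad\sup_J\|w_k\|\leq C2^{-k},
\end{equation}
where $w_k$ is a step function with at most $C2^{kp}$ steps. To see this, approximate $w$ by the step function that is updated each time $w$ has moved by $2^{-k}$, and take differences of consecutive approximations.

\begin{lemma}\label{lem:transfer}\sl
Let $B(t)$ be a strongly continuous family of bounded operators with $\|B(\cdot)f\|_{X^\star}\leq M_B\|f\|$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For right-continuous $w$, we have $\|\one_JBw\|_{X^\star}\leq CM_B\|w\|_{2,J}$.
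\item For $F\in X$, the function $h(t)=\int_0^tB(s)^*F(s)\,\dd s$, defined by duality, is continuous and satisfies $[h]_{q,J}\leq M_B\|\one_JF\|_X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{id:steps} with $p=2$. By \eqref{in:partition}, $\|\one_JBw_k\|_{X^\star}\leq CM_B2^{-k}2^{2k/q'}$, which is summable because $q'>2$. This proves (a). Part (b) follows from $\|h(t)-h(s)\|\leq M_B\|\one_{(s,t)}F\|_X$ and \eqref{in:partition}.
\end{proof}

Let $\Theta$ be a real Fourier multiplier. We write $\dd w=\Theta w\,\dd t+\dd h$ if $w$ is weakly continuous and
\[\langle w(t)-w(s),\phi\rangle=\int_s^t\langle w,\Theta\phi\rangle+\langle h(t)-h(s),\phi\rangle\qquad\forall\phi\in\Dom\Theta.\]

\begin{lemma}\label{lem:ode}\sl
Assume that $\dd w=\Theta w\,\dd t+\dd h$ on $J=[s_0,s_1]$, where $h$ is continuous and $[h]_{q,J}<\infty$. Then $w$ is continuous and
\begin{equation}\label{in:twopoint}
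\|w\|_{2,J}\leq C\big(\|\one_{\Theta\leq0}w(s_0)\|+\|\one_{\Theta>0}w(s_1)\|+[h]_{q,J}\big).
\end{equation}
Moreover, for $L\geq0$ and $t\in J$,
\begin{equation}\label{in:onesided}
\begin{aligned}
\|\one_{\Theta\leq-L}w(t)\|&\leq e^{-L(t-s_0)}\|\one_{\Theta\leq-L}w(s_0)\|+C[h]_{q,J},\\
\|\one_{\Theta\geq L}w(t)\|&\leq e^{-L(s_1-t)}\|\one_{\Theta\geq L}w(s_1)\|+C[h]_{q,J}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By reversal of time and monotone convergence, it suffices to estimate $\one_{-R\leq\Theta\leq-L}w$ uniformly in $R$. So assume that $-R\leq\Theta\leq-L$, $h(s_0)=0$ and $\|h\|_{q,J}\leq1$. Then
\[w(t)=e^{(t-s_0)\Theta}w(s_0)+Kh(t),\qquad Kh(t)=h(t)+\int_{s_0}^t\Theta e^{(t-s)\Theta}h(s)\,\dd s.\]
At each frequency $e^{(t-s_0)\Theta}$ is monotone in $t$, so the first term has $\|\cdot\|_{2,J}$ norm at most $2\|w(s_0)\|$.

At each frequency, $K$ is convolution in time with a measure of total variation at most $2$, acting on functions extended by zero. It is therefore bounded on scalar functions for the norm $\|\cdot\|_{2,J}$. If $\tilde h$ is a step function with values $f_i$, then $\|\cdot\|_{2,J}$ of its Fourier transform at $\xi$ is at most $3(\sum_i|\widehat{f_i}(\xi)|^2)^{1/2}$. Squaring and integrating in $\xi$ gives
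\[\|K\tilde h\|_{2,J}\leq C\Big(\sum_i\|f_i\|^2\Big)^{1/2}.\]
Apply this to the decomposition \eqref{id:steps} of $h$ with $p=q$. We get $\|Kh\|_{2,J}\leq C\sum_k2^{kq/2-k}\leq C$, and the three inequalities follow. Finally, a function of finite $2$-variation has one-sided limits, so it is continuous if it is weakly continuous.
\end{proof}

\subsection{The conjugated equation on short intervals}
Fix a compact interval $I\subset[0,T]$ and $t_0\in I$. To a $\nu$-solution $u$ and a number $\sigma\in\R$ we associate
\begin{equation}\label{def:w}
w(t)=U^\sharp(t_0,t)\,e^{\nu\cdot x-i|\nu|^2t}u(t),\qquad w^\sigma(t)=e^{-\sigma t}w(t).
\end{equation}
Thus $\|w(t)\|=\|\ew u(t)\|$. For $J\subset I$, put
\[\varepsilon(J)=\ell|\nu||I||J|+M^2\|V^\flat\|_J.\]

\begin{proposition}\label{prop:short}\sl
There is $c>0$, depending only on $q$, with the following property. If $\varepsilon(I)\leq c$, then $\dd w^\sigma=(\Lambda-\sigma)w^\sigma\dd t+\dd h^\sigma$ on $I$, and for every $J=[s_0,s_1]\subset I$,
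\begin{equation}\label{in:short}
\|w^\sigma\|_{2,J}\leq C\big(\|w^\sigma(s_0)\|+\|w^\sigma(s_1)\|\big),\qquad[h^\sigma]_{q,J}\leq C\varepsilon(J)\sup_J\|w^\sigma\|.
\end{equation}
\end{proposition}

\begin{proof}
The function $\tilde u=e^{\nu\cdot x-i|\nu|^2t}u$ solves $\partial_t\tilde u=\Lambda\tilde u-i(-\Delta+V)\tilde u$. For $\phi\in\mathcal S(\R^n)$, Duhamel's formula gives $\Lambda U^\sharp(t,t_0)\phi=U^\sharp(t,t_0)(\Lambda+b(t))\phi$, where
\[b(t)=-2\int_{t_0}^tU^\sharp(t_0,s)\,\nu\cdot\nabla V^\sharp(s)\,U^\sharp(s,t_0)\,\dd s.\]
This operator is self-adjoint, with norm at most $2\ell|\nu||I|$. Apply \eqref{id:green} to $u$ and $v=e^{\nu\cdot x+i|\nu|^2t}U^\sharp(t,t_0)\phi$. Since $\mathcal S(\R^n)$ is a core for $\Lambda$, we obtain the equation for $w^\sigma$ with
\[h^\sigma(t)=\int_{t_0}^te^{-\sigma s}\big[b(s)w(s)-iU^\sharp(t_0,s)V^\flat(s)\tilde u(s)\big]\,\dd s.\]
By Lemma \ref{lem:transfer}(b) and \eqref{in:holder}, $h^\sigma$ is continuous and has finite $q$-variation. By Lemma \ref{lem:ode}, $w^\sigma$ is continuous and has finite $2$-variation. Since $e^{-\sigma t}\tilde u=U^\sharp(\cdot,t_0)w^\sigma$, both parts of Lemma \ref{lem:transfer} now give
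\[[h^\sigma]_{q,J}\leq C\varepsilon(J)\|w^\sigma\|_{2,J}.\]
If $c$ is small, this term can be absorbed in \eqref{in:twopoint}, and \eqref{in:short} follows.
\end{proof}

Since all $a_j$ are finite, $\|V^\flat\|_J\to0$ uniformly as $|J|\to0$. Hence there is $N_0\geq4$, independent of $\nu$, such that Proposition \ref{prop:short} applies to all intervals of length at most $2\delta$ whenever
\begin{equation}\label{def:N}
\delta=T/N,\qquad N\in\mathbb N,\qquad N^2\geq C\ell T^2|\nu|+N_0.
\end{equation}

\section{Convexity and almost orthogonality}\label{sec:convex}

Here we prove the two estimates behind the first inequality in \eqref{in:main}. Throughout, $N$ and $\delta$ satisfy \eqref{def:N}.

\begin{proposition}\label{prop:convex}\sl
Every $\nu$-solution satisfies
\begin{equation}\label{in:convex}
\|\ew u(t)\|\leq e^{CN^2}\|\ew u(0)\|^{1-t/T}\|\ew u(T)\|^{t/T}\qquad\forall t\in(0,T).
\end{equation}
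Consequently, $u=0$ if $u(0)=0$ or $u(T)=0$, and
\begin{equation}\label{in:ends}
\|\ew u\|_{X^\star}\leq Me^{CN^2}\big(\|\ew u(0)\|+\|\ew u(T)\|\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $\varphi(t)=\log\|\ew u(t)\|$. Optimizing the first inequality of \eqref{in:short} in $\sigma$, we find $C_1$, depending only on $q$, such that
\[\varphi\big((1-\theta)s_0+\theta s_1\big)\leq(1-\theta)\varphi(s_0)+\theta\varphi(s_1)+C_1\]
for $0<\theta<1$ and $0<s_1-s_0\leq2\delta$. If $\varphi=-\infty$ at one point, this propagates to all of $(0,T)$, and $u=0$. Otherwise the sequence $\varphi(k\delta)-C_1k(N-k)$, $0\leq k\leq N$, is convex. This gives \eqref{in:convex} at the points $k\delta$, and one more use of the local inequality gives it everywhere. For \eqref{in:ends}, use \eqref{in:short} with $\sigma=0$ and Lemma \ref{lem:transfer}(a) on each interval $[k\delta,(k+1)\delta]$.
\end{proof}

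\begin{proposition}\label{prop:ortho}\sl
Let $t$ be a regular time, and assume $\delta\leq\min(t,T-t)$. There is a constant $C_t$, independent of $\nu$ and $N$, such that
\[\Big\|\sum_k\ew u_k(t)\Big\|^2\leq C_t\sum_k\ \sup_{|s-t|\leq\delta}e^{-2k(s-t)/\delta}\|\ew u_k(s)\|^2\]
for every finite family of $\nu$-solutions $u_k$, indexed by integers $k$.
\end{proposition}

\begin{proof}
Define $w_k$ by \eqref{def:w} on $I=[t-\delta,t+\delta]$, and change to the variable $\tau=(s-t)/\delta$. The generator becomes $\Theta=\delta\Lambda$, and variation norms do not change. Let $I_i=[-2^{-i},2^{-i}]$, and let $\varepsilon_i$ be the value of $\varepsilon$ on the corresponding subinterval of $I$. Since $t$ is regular, $\sum_{i\geq0}\varepsilon_i$ is bounded independently of $\nu$ and $N$.

For $i\geq0$, let $\mathcal K_i$ be the family of intervals $K=[\sigma_K,\sigma_K+2^i)$ with $\sigma_K\in2^i\Z$. Denote by $\hat K\in\mathcal K_{i+1}$ the interval that contains $K$. For $K\in\mathcal K_i$, put
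\[w_K=\sum_{k\in K}w_k,\qquad\Pi_K=\one_{|\Theta-\sigma_K|<5\cdot2^i},\]
\[\alpha_K=\sup_{\tau\in I_i}e^{-\sigma_K\tau}\|w_K(\tau)\|,\qquad\beta_K=\sup_{\tau\in I_{i+1}}e^{-\sigma_K\tau}\|(\Id-\Pi_K)w_K(\tau)\|.\]
Note that $\Pi_K\leq\Pi_{\hat K}$. Let $A_i$ and $B_i$ be the norms of $(\alpha_K)$ and $(\beta_K)$ in $\ell^2(\mathcal K_i)$. For large $j$, all the indices $k$ lie in two intervals of $\mathcal K_j$, so that $\|\sum_kw_k(0)\|\leq\sqrt2A_j$. It is therefore enough to bound $\sup_jA_j$ by a multiple of $A_0$.

We first estimate $B_i$. Apply \eqref{in:onesided} to $e^{-\sigma_K\tau}w_K$ on $I_i$ with $L=5\cdot2^i$, and use \eqref{in:short}. This gives
\[\beta_K\leq2e^{-5/2}\sup_{\tau\in I_i}e^{-\sigma_K\tau}\|(\Id-\Pi_K)w_K(\tau)\|+C\varepsilon_i\alpha_K.\]
If $i\geq1$ and $K',K''$ are the halves of $K$, the supremum is at most $e^{1/2}(\beta_{K'}+\beta_{K''})$. Since $2\sqrt2e^{-2}<1/2$, we get $B_i\leq\frac12B_{i-1}+C\varepsilon_iA_i$. As $B_0\leq A_0$,
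\begin{equation}\label{in:tails}
\sum_{i\leq j}B_i\leq2A_0+C\sum_{i\leq j}\varepsilon_iA_i.
\end{equation}

Next, for $H\in\mathcal K_j$ we have the telescoping identity
\[w_H=\sum_{\substack{K\in\mathcal K_0\\K\subset H}}\Pi_Kw_K+\sum_{i<j}\sum_{\substack{K\in\mathcal K_i\\K\subset H}}(\Pi_{\hat K}-\Pi_K)w_K+(\Id-\Pi_H)w_H.\]
In each sum over $K$, the Fourier supports of the terms have bounded overlap. Moreover, $e^{-\sigma_H\tau}\leq e^{1/2}e^{-\sigma_K\tau}$ for $\tau\in I_{j+1}$ and $K\subset H$. Hence
\[\Big(\sum_{H\in\mathcal K_j}\sup_{\tau\in I_{j+1}}e^{-2\sigma_H\tau}\|w_H(\tau)\|^2\Big)^{1/2}\leq C\Big(A_0+\sum_{i\leq j}B_i\Big).\]
Splitting each interval of $\mathcal K_{j+1}$ into its halves, we see that $A_{j+1}$ is at most $\sqrt2e^{1/2}$ times the left-hand side. By \eqref{in:tails},
\[A_{j+1}\leq CA_0+C\sum_{i\leq j}\varepsilon_iA_i.\]
The discrete Gronwall inequality gives $A_j\leq CA_0\exp(C\sum_i\varepsilon_i)$.
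\end{proof}

\section{Physical solutions with exponential decay}\label{sec:physical}

The data involve only physical solutions, while the previous section concerns $\nu$-solutions. We now connect the two classes. In this section $\nu\neq0$ is fixed, and no uniformity in $\nu$ is needed.

\begin{theorem}\label{th:domains}\sl
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $f\in\D_\nu$, then $\U f$ is a $\nu$-solution.
\item For every $t\in[0,T]$, the space $\U_t\D_\nu$ is a core for multiplication by $\ew$.
\item The operator $\A_\nu$ is well defined and injective, with dense domain and range. For each $g\in\Dom\A_\nu$ there is a $\nu$-solution with $\ew u(0)=g$ and $\ew u(T)=\A_\nu g$.
\item For each $\tilde g\in\Dom\A_\nu^*$ there is a $(-\nu)$-solution $v$ for the potential $\overline V$ with $e^{-\nu\cdot x}v(0)=\A_\nu^*\tilde g$ and $e^{-\nu\cdot x}v(T)=\tilde g$.
\end{enumerate}
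\end{theorem}

All four statements follow from the next result.

\begin{proposition}\label{prop:inverse}\sl
There are linear maps $R_\sigma:X\cap X_\nu\to X^\star\cap X^\star_\nu$, $\sigma\in\R$, such that $P_VR_\sigma F=F$ and
\begin{equation}\label{in:R}
\|e^{\nu\cdot x-\sigma t}R_\sigma F\|_{X^\star}\lesssim\|e^{\nu\cdot x-\sigma t}F\|_X,
\end{equation}
with a constant independent of $\sigma$. As $\sigma\to+\infty$, $R_\sigma F$ converges in $X^\star$ to the solution of $P_Vu=F$ with $u(0)=0$. As $\sigma\to-\infty$, it converges to the solution with $u(T)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:domains}]
(a) Let $u=\U f$, and let $F$ be bounded with compact support. Proposition \ref{prop:inverse}, applied to $\overline V$ and $-\nu$, gives $v\in X^\star\cap X^\star_{-\nu}$ with $P_{\overline V}v=F$. By \eqref{id:green} without weights and \eqref{in:R},
\[\Big|\int_\Sigma u\overline F\Big|\lesssim\big(\|\ew u(0)\|+\|\ew u(T)\|\big)\|e^{-\nu\cdot x}F\|_X.\]
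Hence $u\in X^\star_\nu$.

(b) Take $g\in C_c^\infty(\R^n)$, regarded as constant in time. Put $F=P_Vg\in X\cap X_\nu$ and
\[u_\sigma=g-R_\sigma(\one_{(t,T)}F)-R_{-\sigma}(\one_{(0,t)}F).\]
This is both a physical solution and a $\nu$-solution, so $u_\sigma(t)\in\U_t\D_\nu$. By \eqref{in:R},
\[\|\ew(u_\sigma(t)-g)\|\lesssim\|e^{\nu\cdot x-\sigma|\cdot-t|}F\|_X,\]
which tends to zero as $\sigma\to+\infty$. The limits in $X^\star$ of the two corrections vanish at time $t$, so $\|u_\sigma(t)-g\|\to0$ as well. It remains to note that $C_c^\infty(\R^n)$ is a core for $\ew$.

(c) The domain and the range are dense by (b) with $t=0$ and $t=T$. By (a) and \eqref{in:ends}, every pair in the closure of the graph consists of the weighted end values of a $\nu$-solution. By Proposition \ref{prop:convex}, one of these values vanishes only if both do. So the operator is closable and its closure is injective.

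(d) For $u\in X^\star\cap X^\star_\nu$ with $P_Vu\in X\cap X_\nu$, define
\[\mathsf L(u)=i\langle\ew u(T),\tilde g\rangle-i\langle\ew u(0),\A_\nu^*\tilde g\rangle.\]
If $P_Vu=0$, then $u(0)\in\D_\nu$ and $\mathsf L(u)=0$. Therefore $\mathsf L(u)=\mathsf L(R_0P_Vu)$ in general. By \eqref{in:R}, the functional $F\mapsto\mathsf L(R_0F)$ is bounded for the norm of $X_\nu$, so it equals $\int_\Sigma F\overline v$ for some $v\in X^\star_{-\nu}$. Thus
\[\int_\Sigma P_Vu\,\overline v=\mathsf L(u)\qquad\forall u\in C_c^\infty([0,T]\times\R^n).\]
This shows first that $P_{\overline V}v=0$, and then, by \eqref{id:green}, that $v$ has the stated end values.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
Write $V=W+Z$, where $W=V^\sharp+V^\flat*\gamma_\rho$. Then $\|Z\|_{(0,T)}\to0$ as $\rho\to0$. Also, $W$ is entire in $x$, and
\begin{equation}\label{in:strip}
\int_0^T\sup_{|\mathrm{Im}\,x|\leq R}|\nabla W(t,x)|\,\dd t<\infty\qquad\forall R>0.
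\end{equation}
Let $U=U_W$ and $\chi(\mu)=\pi^{-1/2}\int_{-\infty}^\mu e^{-s^2}\dd s$. The function $\chi$ is entire, and
\begin{equation}\label{in:chi}
|\chi(\mu+iy)-\one_{\mu>0}|\lesssim e^{-\mu^2}\qquad\forall\mu\in\R,
\end{equation}
locally uniformly in $y\in\R$. Define
\[S_\sigma F(t)=\int_0^TS_\sigma(t,s)F(s)\,\dd s,\qquad S_\sigma(t,s)=-iU(t,0)\big[\one_{t>s}-\chi(\Lambda-\sigma)\big]U(0,s).\]
This is the forward solution operator plus a homogeneous solution, so $P_WS_\sigma=\Id$ on $X$.

\emph{Step 1: a bound without weight.}
Partition $(0,T)$ into consecutive intervals $J_1,\dots,J_p$, take $L>0$, and put
\[SF=\sum_kS_{\sigma+kL}(\one_{J_k}F).\]
We claim that $\|S\|_{X\to X^\star}\leq M_0$, with $M_0$ independent of $\rho$, $\sigma$, $L$ and the partition. The forward solution operator is bounded by Proposition \ref{prop:direct}(b). The remaining part is $iU(t,0)g$, where
\[\langle g,f\rangle=\int_0^T\big\langle F(s),U_{\overline W}(s,0)w(s)\big\rangle\,\dd s,\qquad w(s)=\sum_k\one_{J_k}(s)\,\chi(\Lambda-\sigma-kL)f.\]
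Since $\chi$ is monotone on $\R$ with values in $[0,1]$, we have $\|w\|_{2,[0,T]}\leq2\|f\|$. Lemma \ref{lem:transfer}(a) gives $\|g\|\lesssim\|F\|_X$, which proves the claim. We now fix $\rho$ so that $M_0\|Z\|_{(0,T)}\leq1/2$.

\emph{Step 2: a weighted bound for $S_\sigma$.}
We claim that there is $M_1$, independent of $\sigma$, such that
\begin{equation}\label{in:Ssigma}
\|e^{\nu\cdot x-\sigma t}S_\sigma F\|_{X^\star}\leq M_1\|e^{\nu\cdot x-\sigma t}F\|_X\qquad\forall F\in X\cap X_\nu.
\end{equation}
For $z\in\C$ and $\tau\in[0,T]$, let $U^{z,\tau}$ be the propagator for the potential $W(t,x+2z(t-\tau)\nu)$. By \eqref{in:strip}, the difference between this potential and $W$ belongs to $L^1_tL^\infty_x$, and it is entire in $z$ and Lipschitz in $\tau$ with values in that space. The operator $U(0,t)U^{z,\tau}(t,0)$ solves a linear differential equation whose coefficient is this difference conjugated by $U$. It follows that
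\[B_z(t):=U^{z,t}(t,0)=U(t,0)C_z(t),\]
where $C_z(t)$ and $C_z(t)^{-1}$ are entire in $z$, and are continuous and of bounded variation in $t$ for the operator norm.

For real $z$, a Galilean transformation gives
\[e^{-iz\nu\cdot x}U(t,0)e^{iz\nu\cdot x}=e^{-iz^2|\nu|^2t}B_z(t)e^{-izt\Lambda}.\]
Hence $e^{-iz\nu\cdot x}S_\sigma(t,s)e^{iz\nu\cdot x}$ equals
\[-ie^{-iz^2|\nu|^2(t-s)}B_z(t)\,e^{-iz(t-s)\Lambda}\big[\one_{t>s}-\chi(\Lambda-\sigma+2z|\nu|^2)\big]B_z(s)^{-1}.\]
By \eqref{in:chi}, the last expression is a bounded operator for $\mathrm{Im}\,z\geq0$. It is weakly continuous there and holomorphic for $\mathrm{Im}\,z>0$. The first expression is entire in $z$ when tested on two functions in $C_c^\infty(\R^n)$. So they agree at $z=i$. With $B=B_i$ and $\Theta=\Lambda-\sigma$, this reads
\[e^{\nu\cdot x-\sigma t}S_\sigma(t,s)e^{-\nu\cdot x+\sigma s}=-ie^{i|\nu|^2(t-s)}B(t)\big[K_1(t-s)+K_2(t-s)\big]B(s)^{-1},\]
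where
\[K_1(\tau)=e^{\tau\Theta}\big[\one_{\tau>0}-\one_{\Theta>0}\big],\qquad K_2(\tau)=e^{\tau\Theta}\big[\one_{\Theta>0}-\chi(\Theta+2i|\nu|^2)\big].\]

By density it suffices to prove \eqref{in:Ssigma} for $F$ bounded with compact support. By Lemma \ref{lem:transfer}(a), the families $B(t)$ and $(B(t)^{-1})^*=U_{\overline W}(t,0)(C_i(t)^{-1})^*$ both satisfy the hypothesis of that lemma. So the function
\[h(t)=\int_0^te^{-i|\nu|^2s}B(s)^{-1}e^{\nu\cdot x-\sigma s}F(s)\,\dd s\]
has $[h]_{q,[0,T]}\lesssim\|e^{\nu\cdot x-\sigma t}F\|_X$. Put $w_j(t)=\int_0^TK_j(t-s)\,\dd h(s)$. Then $\dd w_1=\Theta w_1\dd t+\dd h$, and $\one_{\Theta\leq0}w_1(0)=\one_{\Theta>0}w_1(T)=0$. Thus \eqref{in:twopoint} bounds $\|w_1\|_{2,[0,T]}$. By \eqref{in:chi}, $K_2$ and its first two derivatives are bounded in operator norm for $|\tau|\leq T$, uniformly in $\sigma$. After an integration by parts, $w_2$ is bounded and Lipschitz, with constants $\lesssim\sup\|h\|$. Lemma \ref{lem:transfer}(a), applied to $B(w_1+w_2)$, proves \eqref{in:Ssigma}.

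\emph{Step 3: the Neumann series.}
Choose the partition so that $M_1\|Z\|_{J_k}\leq1/4$ for all $k$. Let $\varphi$ be the convex piecewise linear function with $\varphi(0)=0$ and slope $\sigma+kL$ on $J_k$, and define
\[\tn F=\sum_k\|\one_{J_k}e^{\nu\cdot x-\varphi}F\|_X.\]
If $\varphi_k$ is the affine function that equals $\varphi$ on $J_k$, then $\varphi\geq\varphi_k+L\dist(\cdot,J_k)$. By \eqref{in:holder} and \eqref{in:Ssigma},
\[\tn{ZS_{\sigma+kL}(\one_{J_k}F)}\leq M_1\Big(\sum_l\|e^{-L\dist(\cdot,J_k)}Z\|_{J_l}\Big)\|\one_{J_k}e^{\nu\cdot x-\varphi}F\|_X.\]
The sum in parentheses tends to $\|Z\|_{J_k}$ as $L\to\infty$. We can therefore fix $L$, independent of $\sigma$, so that $\tn{ZSF}\leq\frac12\tn F$. By Step 1, also $\|ZSF\|_X\leq\frac12\|F\|_X$. The series
\[R_\sigma=S\sum_{m\geq0}(ZS)^m\]
thus converges with and without weight. Since $P_VS=\Id-ZS$, it is a right inverse of $P_V$. It satisfies \eqref{in:R} because $\varphi(t)-\sigma t$ is bounded and does not depend on $\sigma$.

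Finally, $\chi(\Lambda-\sigma-kL)$ tends strongly to $0$ as $\sigma\to+\infty$, and to $\Id$ as $\sigma\to-\infty$. Hence $S$ tends strongly, from $X$ to $X^\star$, to the forward or the backward solution operator of $P_W$, respectively. The series converges uniformly in $\sigma$, so the last assertions follow.
\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{sec:proof1}

Fix a regular time $t$ and put $\theta=t/T$. Let $N$ be the least integer that satisfies \eqref{def:N} and $\delta\leq\min(t,T-t)$. Let $\mathsf K=C_t^{1/2}e^{CN^2+N}$, with the constants of Section \ref{sec:convex}. Then
\begin{equation}\label{in:K}
\log\mathsf K\leq C\ell T^2|\nu|+C',
\end{equation}
where $C'$ depends on $t$ and on the decomposition of $V$, but not on $\nu$.

\begin{lemma}\label{lem:upper}\sl
Let $A$ be a closed, densely defined, injective operator on $L^2$. Assume that for every $g\in\Dom A$ there is a $\nu$-solution $u$ with $\ew u(0)=g$ and $\ew u(T)=Ag$. Then
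\[\|\ew u(t)\|\leq\mathsf K\big\||A|^\theta g\big\|.\]
\end{lemma}

\begin{proof}
For $k\in\Z$, let $g_k=\one_{[e^{kN},e^{(k+1)N})}(|A|)g$, and let $u_k$ be the corresponding solution. Since $\|Ag_k\|\leq e^{(k+1)N}\|g_k\|$, Proposition \ref{prop:convex} gives
\[\|\ew u_k(s)\|\leq e^{CN^2}e^{(k+1)s/\delta}\|g_k\|\qquad\forall s\in[0,T].\]
Therefore
\[e^{-k(s-t)/\delta}\|\ew u_k(s)\|\leq e^{CN^2+N}e^{kN\theta}\|g_k\|\leq e^{CN^2+N}\big\||A|^\theta g_k\big\|.\]
The vectors $|A|^\theta g_k$ are orthogonal, so Proposition \ref{prop:ortho} proves the claim for finite sums of the $g_k$. These sums converge to $g$ in the graph norm of $A$. By \eqref{in:ends}, the corresponding solutions converge to $u$.
\end{proof}

Take $f\in\D_\nu$, and put $u=\U f$ and $g=\ew f$. By Theorem \ref{th:domains}(a) and (c), Lemma \ref{lem:upper} gives
\[\|\ew u(t)\|\leq\mathsf K\big\||\A_\nu|^\theta g\big\|.\]
By Theorem \ref{th:domains}(d), the lemma also applies to $(\A_\nu^*)^{-1}$, with $\overline V$ and $-\nu$ in place of $V$ and $\nu$. In the polar decomposition $\A_\nu=O|\A_\nu|$ the factor $O$ is unitary, so $|(\A_\nu^*)^{-1}|=|\A_\nu|^{-1}$. Given $g'\in\Dom|\A_\nu|^{-1}$, let $v$ be the adjoint solution with $e^{-\nu\cdot x}v(0)=g'$. By \eqref{id:green},
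\[|\langle g,g'\rangle|=|\langle u(t),v(t)\rangle|\leq\mathsf K\|\ew u(t)\|\,\big\||\A_\nu|^{-\theta}g'\big\|.\]
Choose $g'=|\A_\nu|^{2\theta}\one_{[1/R,R]}(|\A_\nu|)g$ and let $R\to\infty$. We obtain
\[\big\||\A_\nu|^\theta g\big\|\leq\mathsf K\|\ew u(t)\|.\]
This proves \eqref{in:main}, where $\kappa(|\nu|)$ is the infimum of the right-hand side of \eqref{in:K} over the decompositions of Section \ref{sec:pre}. Since $\ell$ can be arbitrarily small, $\kappa(\lambda)=o(\lambda)$. If $V^\sharp=0$, we take $\ell=0$.

By \eqref{in:main} and Theorem \ref{th:domains}(b), the form that defines $\G=\G_\nu(t)$ is densely defined and closable, and its closure has domain $\U_t^{-1}\Dom\ew$. With $\mathcal B=\U_t^*e^{2\nu\cdot x}\,\U_t$ and $\kappa=\kappa(|\nu|)$, we have
\begin{equation}\label{in:forms}
e^{-2\kappa}\mathcal B\leq\G\leq e^{2\kappa}\mathcal B
\end{equation}
as closed forms. It remains to take logarithms. For $R>1$, consider the bounded function
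\[L_R(y)=\int_{1/R}^R\Big(\frac1{1+s}-\frac1{y+s}\Big)\dd s=\log\frac{Ry+1}{y+R}.\]
It is operator monotone, and $L_R(ey)\leq L_R(y)+1$; more generally, $L_R(e^{2\kappa}y)\leq L_R(y)+2\kappa$. Hence \eqref{in:forms} implies
\[\|L_R(\G)-L_R(\mathcal B)\|_{\mathcal L(L^2)}\leq2\kappa.\]
As $R\to\infty$, $L_R(y)\to\log y$ and $|L_R(y)|$ increases. By the spectral theorem, $\log\G$ and $\log\mathcal B$ have the same domain, and their difference has norm at most $2\kappa$. If $V$ is real, then $\U_t$ is unitary and $\log\mathcal B=2\nu\cdot\x(t)$. This proves \eqref{in:formula}.\qed

\begin{remark}\label{rem:complex}
Suppose that $V$ is complex. Let $\Pi_s$ be the orthogonal projection onto $\U_t^{-1}L^2(\{\omega\cdot x\leq s\})$, and let $Y_\omega=\int s\,\dd\Pi_s$. We have
\[\|e^{\lambda Y_\omega}f\|^2=\int_\R2\lambda e^{2\lambda s}\|(\Id-\Pi_s)f\|^2\,\dd s.\]
The distance $\|(\Id-\Pi_s)f\|$ is comparable to $\|\one_{\omega\cdot x>s}\,\U_tf\|$, with constants depending only on the norms of $\U_t$ and $\U_t^{-1}$. Therefore \eqref{in:forms} holds with $e^{2\lambda Y_\omega}$ in place of $\mathcal B$, after adding a constant to $\kappa$. It follows that $(2\lambda)^{-1}\log\G_{\lambda\omega}(t)$ converges to $Y_\omega$ in the sense of \eqref{in:formula}.

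The operator $\U_t^{-1}\one_{\omega\cdot x\leq s}\,\U_t$ is the projection onto the range of $\one_{Y_\omega\leq s}$ along the range of $\one_{Y_{-\omega}\leq-s}$. Integrating $e^{iks}$ against these projections gives $e^{ik\omega\cdot\x(t)}$.
\end{remark}

\begin{remark}\label{rem:noise}
Suppose that the moments $\int e^{2\lambda\omega\cdot x}|\U_Tf|^2$ are replaced by a measured quadratic form that lies between $L^{-2}$ and $L^2$ times the true one. By the L\"owner--Heinz inequality, the middle term of \eqref{in:main} changes by a factor of at most $L^{t/T}$. So the error in \eqref{in:formula} increases by at most $t\log L/(T\lambda)$.

For example, consider a detector whose unknown efficiency lies between two positive constants, and which misplaces each particle by at most $\eta$. Then $L\lesssim e^{\lambda\eta}$, and the predicted position operator has error at most $\eta t/T+o(1)$ as $\lambda\to\infty$.
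\end{remark}

\section{Proof of Theorem \ref{th:2}}\label{sec:proof2}

Both parts rest on one estimate. For $g\in\mathcal S(\R^n)$ and $\xi\in\R^n$, the free wave $u_\xi(\tau)=e^{i(\tau-t)\Delta}(e^{-i\xi\cdot x}g)$ satisfies
\begin{equation}\label{id:boost}
|u_\xi(\tau,x)|=\big|e^{i(\tau-t)\Delta}g\big|\big(x+2(\tau-t)\xi\big).
\end{equation}
In particular, $\|u_\xi\|_{X^\star}\lesssim\|g\|$ uniformly in $\xi$. Since $P_Vu_\xi=-Vu_\xi$, Proposition \ref{prop:direct}(b) gives
\begin{equation}\label{in:duhamel}
\|U_V(s_1,s_0)u_\xi(s_0)-u_\xi(s_1)\|\lesssim\|\one_{(s_0,s_1)}Vu_\xi\|_X.
\end{equation}

To prove (a), take $\xi=k\omega$ and $(s_0,s_1)=(0,t)$. For $\tau\neq t$, the translation in \eqref{id:boost} has a component in $E_j$ that tends to infinity with $k$. If $V_j$ is bounded with compact support, or if $b_j=\infty$, its contribution to \eqref{in:duhamel} tends to zero by dominated convergence. The other cases follow by density and \eqref{in:holder}. Therefore
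\[e^{ik\omega\cdot x}\,\U_t\,e^{-it\Delta}e^{-ik\omega\cdot x}g\longrightarrow g.\]
By uniform boundedness this holds for all $g\in L^2$. Applying $\U_t^{-1}$ gives \eqref{id:wave}.

To prove (b), take $\xi=z/(2s)$ and $(s_0,s_1)=(t,t+s)$. Now the translation in \eqref{id:boost} has length at most $|z|$. Since $V^\sharp$ grows at most linearly, the right-hand side of \eqref{in:duhamel} is $O(s+\|V^\flat\|_{(t,t+s)})$. Moreover,
\[e^{i|z|^2/(4s)}e^{i\xi\cdot x}e^{is\Delta}e^{-i\xi\cdot x}=e^{is\Delta}e^{iz\cdot D}.\]
Hence, strongly as $s\downarrow0$,
\begin{align*}
e^{i|z|^2/(4s)}e^{i\xi\cdot\x(t+s)}e^{-i\xi\cdot\x(t)}&=e^{i|z|^2/(4s)}\,\U_{t+s}^{-1}e^{i\xi\cdot x}U_V(t+s,t)e^{-i\xi\cdot x}\,\U_t\\
&\longrightarrow\U_t^{-1}e^{iz\cdot D}\,\U_t.
\end{align*}
Since $e^{iz\cdot D}$ is translation by $z$, this proves \eqref{id:rho}. Fourier inversion in $k$ gives $\varrho$. Fixing $g\neq0$ and varying $f$ gives $\U_t$ up to a scalar.

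The function $(\U_t^{-1})^*g$ is a physical solution for $\overline V$. Testing against products $\phi(x)\psi(y)$ and using the product rule in $t$, we obtain \eqref{id:V}. Finally, let $f$ and $g$ range over a countable dense subset of $L^2$. For each $t$, the operator $\U_t$ is invertible, so at almost every $(x,y)$ one of the corresponding functions $\varrho$ does not vanish. Thus \eqref{id:V} yields $V(t,x)-V(t,y)$ almost everywhere.\qed

\section{Linear growth and the non-abelian X-ray transform}\label{sec:limits}

We first show that the growth condition cannot be relaxed. Then we apply the method to a problem in integral geometry.

\subsection{Failure for linear growth}
Take a real function $c\in C_c^\infty(0,T)$ and $\omega\in\Sph^{n-1}$, and let
\[V(t,x)=-\tfrac12c''(t)\,\omega\cdot x-\tfrac14c'(t)^2.\]
Passing to an accelerated frame, one checks that
\[\U_tf(x)=e^{ic'(t)\omega\cdot x/2}\,(e^{it\Delta}f)(x-c(t)\omega).\]
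Thus $\U_T=e^{iT\Delta}$ for every $c$, while $\x(t)=x+2tD+c(t)\omega$. No procedure can recover $\x(t)$ from $\U_T$ once $\mathsf m(r)=o(r)$ is replaced by $\mathsf m(r)=\epsilon r$, however small $\epsilon$ is.

\subsection{An inversion formula for the non-abelian X-ray transform}
Let $\Phi$ be a continuous field of skew-Hermitian $m\times m$ matrices with compact support in $(0,T)\times\R$. For each slope $\zeta\in\R$, let $\Psi(t,y,\zeta)$ solve
\[(\partial_t+\zeta\partial_y+\Phi(t,y))\Psi=0,\qquad\Psi|_{t=0}=\Id.\]
The function $\Psi(T,\cdot,\cdot)$ is the non-abelian X-ray transform of $\Phi$. For regular fields, its injectivity goes back to Novikov \cite{No} and Eskin \cite{Es}. Reconstruction is known for small fields \cite{No} and for piecewise constant ones \cite{GN}. We are not aware of a closed inversion formula for general fields.

On $L^2(\R_y\times\R_\zeta;\C^m)$, define
\[\U_tf(y,\zeta)=\Psi(t,y,\zeta)f(y-t\zeta,\zeta).\]
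The operator $\U_T$ is given by the data. Let $\G_\lambda(t)$ be built from it as in the introduction, with the self-adjoint operator $\lambda i\partial_\zeta$ in place of $\nu\cdot x$.

\begin{theorem}\sl
For every $t\in(0,T)$, the operators $(2\lambda)^{-1}\log\G_\lambda(t)$ converge as $\lambda\to\infty$ to $Y(t)=\U_t^{-1}i\partial_\zeta\,\U_t$, with an error $O(1/\lambda)$ in operator norm. Moreover,
\[\U_t^{-1}f=\lim_{k\to\infty}e^{ikY(t)}e^{t\zeta\partial_y}e^{k\partial_\zeta}f.\]
This gives $\Psi$, and hence $\Phi=-(\partial_t\Psi+\zeta\partial_y\Psi)\Psi^{-1}$.
\end{theorem}

\begin{proof}
Put $x_1=y$ and take the Fourier transform in $\zeta$, so that $\zeta=D_2$ and $i\partial_\zeta=x_2$. Then $\U$ is the evolution generated by $Q(D)+V$, where $Q(\xi)=\xi_1\xi_2$ and $V=-i\Phi(t,x_1)$. This potential is Hermitian, bounded and uniformly continuous. So we can take $V^\sharp=0$, $X=L^1_tL^2_x$ and $q=1$. Every time is regular, and no dispersive estimate is needed.

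Apart from that estimate, the preceding proofs used the Laplacian only as a real quadratic polynomial in $D$, through the identity
\[Q(D+z\nu)=Q(D)+z\Lambda+z^2Q(\nu),\qquad\Lambda=\nabla Q(\nu)\cdot D.\]
They never used that the values of the potential commute with each other. The proofs of Theorems \ref{th:1} and \ref{th:2}(a) therefore apply with $Q(\nu)$, $\nabla Q(\nu)$ and $V^*$ in place of $|\nu|^2$, $2\nu$ and $\overline V$. We take $\omega=e_2$. The translation in \eqref{id:boost} is then in the direction $\nabla Q(e_2)=e_1$, along which $V$ has compact support.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:direct}}\label{app}

We start with (a). The terms containing $V^\flat$ are integrable by \eqref{in:holder} and cancel, so we may assume $V=V^\sharp$. Mollify $\ew u$ and $e^{-\nu\cdot x}v$ in $x$ at scale $\epsilon$, with an even, non-negative, compactly supported kernel. The mollified functions and all their $x$-derivatives belong to $L^\infty_tL^2_x$. They solve the conjugated equations, with the mollified right-hand sides, which belong to $L^1_tL^2_x$, plus commutators with $V^\sharp$. These commutators are $O(\epsilon)$ in $L^\infty_tL^2_x$ because $\nabla V^\sharp$ is bounded.

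Differentiate in $t$ the pairing of the two mollified functions, with a cut-off $\eta(x/R)$ inserted. The terms containing $V^\sharp$ cancel pointwise. After integrating by parts, the terms containing the constant-coefficient operators are $O(1/R)$. Let $R\to\infty$ and then $\epsilon\to0$. Since mollifications converge in $X$ and in $L^2$, we obtain \eqref{id:green}.

For (b) we use two published results. Fujiwara \cite{Fu} considers real potentials that are measurable in $t$ and smooth in $x$, are bounded for $|x|\leq1$, and have bounded $x$-derivatives of all orders at least two. He shows that the propagator is unitary and preserves $\mathcal S(\R^n)$, and that for small $|t-s|>0$ its kernel has the form
\[|t-s|^{-n/2}\,\alpha(t,s,x,y)\exp\Big(i\frac{|x-y|^2}{4(t-s)}+i(t-s)\beta(t,s,x,y)\Big).\]
Here $\beta$ is real. All derivatives of $\alpha$ in $(x,y)$, and those of $\beta$ of order at least two, are uniformly bounded. Asada and Fujiwara \cite{AF} show that an operator on $L^2(\R^d)$ with kernel $\alpha e^{i\tau\phi}$ has norm $O(|\tau|^{-d/2})$ for $|\tau|\geq1$. Their hypotheses are that $\phi$ is real, that $\alpha$ and $\partial_x\partial_y\phi$ are bounded together with all their derivatives, and that $|\det\partial_x\partial_y\phi|$ is bounded below.

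Freeze the components of $x$ and $y$ in $E_j$ and apply the second result on $E_j^\perp$. For small $|t-s|$ we get
\[\|U^\sharp(t,s)\|_{L^1_{E_j}L^2_{E_j^\perp}\to L^\infty_{E_j}L^2_{E_j^\perp}}\lesssim|t-s|^{-d_j/2}.\]
Note that $2/q_j'=d_j(1/2-1/r_j')<1$. Interpolation with the $L^2$ bound, the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality give $\|U^\sharp(\cdot,s)f\|_{X^\star}\lesssim\|f\|$, first on short intervals and then on $[0,T]$. By Lemma \ref{lem:transfer}, Duhamel's integral maps $X$ boundedly into $X^\star\cap C([0,T];L^2)$.

By \eqref{in:holder}, the equation with potential $V$ can now be solved by a Neumann series on each interval $J$ where $\|V^\flat\|_J$ is small. Finitely many such intervals cover $[0,T]$. The same intervals work for $V^\flat*\gamma_\rho$, because convolution with $\gamma_\rho$ does not increase these norms. Uniqueness follows from \eqref{id:green} and existence for $\overline V$.\qed

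\begin{thebibliography}{99}

\bibitem{AF} K. Asada and D. Fujiwara, On some oscillatory integral transformations in $L^2(\R^n)$, \emph{Japan. J. Math.} 4 (1978), 299--361.

\bibitem{CCPZ1} M. Cañizares, P. Caro, I. Parissis and T. Zacharopoulos, The initial-to-final-state inverse problem with time-independent potentials, arXiv:2503.06205.

\bibitem{CCPZ2} M. Cañizares, P. Caro, I. Parissis and T. Zacharopoulos, The initial-to-final-state inverse problem with critically-singular potentials, arXiv:2602.12122.

\bibitem{CZ} M. Cañizares and T. Zacharopoulos, Stability estimates for the initial-to-final-state inverse problem, arXiv:2609.00257.

\bibitem{CR1} P. Caro and A. Ruiz, An inverse problem for data-driven prediction in quantum mechanics, \emph{J. Math. Phys.} 65 (2024).

\bibitem{CR2} P. Caro and A. Ruiz, The initial-to-final-state inverse problem with unbounded potentials and Strichartz estimates, arXiv:2512.04796.

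\bibitem{EW} V. Enss and R. Weder, The geometrical approach to multidimensional inverse scattering, \emph{J. Math. Phys.} 36 (1995), 3902--3921.

\bibitem{EKPV} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, Hardy's uncertainty principle, convexity and Schr\"odinger evolutions, \emph{J. Eur. Math. Soc.} 10 (2008), 883--907.

\bibitem{Es} G. Eskin, On non-abelian Radon transform, \emph{Russ. J. Math. Phys.} 11 (2004), 391--408.

\bibitem{Fu} D. Fujiwara, Remarks on convergence of the Feynman path integrals, \emph{Duke Math. J.} 47 (1980), 559--600.

\bibitem{GN} P. Gupta and R. G. Novikov, Discrete non-abelian X-ray transforms, arXiv:2510.09611.

\bibitem{IK} A. D. Ionescu and C. E. Kenig, $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations, \emph{Acta Math.} 193 (2004), 193--239.

\bibitem{Jia} Q. Jia, Determining potentials from the scattering map of the time-dependent Schr\"odinger equation, arXiv:2606.26581.

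\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, On unique continuation for nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 56 (2003), 1247--1262.

\bibitem{KT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, \emph{Comm. Pure Appl. Math.} 58 (2005), 217--284.

\bibitem{KA} F. Kubo and T. Ando, Means of positive linear operators, \emph{Math. Ann.} 246 (1980), 205--224.

\bibitem{No} R. G. Novikov, On determination of a gauge field on $\R^d$ from its non-abelian Radon transform along oriented straight lines, \emph{J. Inst. Math. Jussieu} 1 (2002), 559--629.

\bibitem{PW} W. Pusz and S. L. Woronowicz, Functional calculus for sesquilinear forms and the purification map, \emph{Rep. Math. Phys.} 8 (1975), 159--170.

\bibitem{We} R. Weder, Inverse scattering for $N$-body systems with time-dependent potentials, in \emph{Inverse Problems of Wave Propagation and Diffraction}, Lecture Notes in Phys. 486, Springer, 1997, 27--46.

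\bibitem{Wo} T. H. Wolff, A note on interpolation spaces, in \emph{Harmonic Analysis}, Lecture Notes in Math. 908, Springer, 1982, 199--204.

\bibitem{Zh} X. Zhou, Inverse scattering transform for the time dependent Schr\"odinger equation with applications to the KPI equation, \emph{Comm. Math. Phys.} 128 (1990), 551--564.

\end{thebibliography}

\end{document}
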